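\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}

\begin{document}

\title[Small doubling without amenability]{Small doubling without amenability and applications to approximate lattices and quasimorphisms}
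\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lagarias' characterization of Meyer sets in every locally compact second countable group: a subset $X$ of finite covolume has a uniformly locally finite difference set $X^{-1}X$ if and only if it is covered by finitely many right translates of an approximate lattice. For relatively dense sets the bounds are polynomial in the doubling constant. Since hulls of approximate lattices need not carry invariant measures, we measure point sets along random walks. We also show that the definitions of approximate lattices by stationary measures and by finite covolume agree, that ergodic invariant point processes with uniformly discrete return times come from model sets, and that every algebraic quasihomomorphism between countable groups is a bounded perturbation of an Ulam quasimorphism.
\end{abstract}
\maketitle

\section{Introduction}
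The subject of this article is the passage from small doubling to approximate group structure for discrete subsets of non-amenable groups. The question comes from the theory of quasicrystals, and its answer has consequences for stationary measures on hulls and for quasimorphisms with non-commutative targets.

\subsection{Lagarias' theorem in locally compact groups}
Let $G$ be a locally compact second countable (lcsc) group with left Haar measure $m$. A set $X\subset G$ has \emph{finite covolume} if $X\cF=G$ for a Borel set $\cF$ with $m(\cF)<\infty$, and it is \emph{relatively dense} if $\cF$ can be chosen compact. It is \emph{uniformly discrete} if $e$ is isolated in $X^{-1}X$. In that case it is also \emph{uniformly locally finite}, which means that $\sup_{g}|X\cap gC|<\infty$ for every compact set $C$. A symmetric set $\Lambda\ni e$ is a \emph{$k$-approximate subgroup} \cite{Tao} if $\Lambda^2\subset F\Lambda$ for a set $F$ with $|F|\le k<\infty$. Following Hrushovski \cite{H20} we call a uniformly discrete approximate subgroup of finite covolume an \emph{approximate lattice}. The relatively dense ones are the \emph{uniform} approximate lattices of Bj\"orklund and Hartnick \cite{BH18}.

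A basic theorem of aperiodic order, due to Lagarias \cite{Lag}, says that a relatively dense set $X\subset\bR^n$ for which $X-X$ is uniformly discrete is a Meyer set, i.e.\ is covered by finitely many translates of an approximate lattice. Konieczny \cite{Kon} gave a quantitative version. Machado \cite{MacLag} extended the theorem to unimodular amenable groups. Using superrigidity he also treated simple groups of higher rank, assuming that both $X^{-1}X$ and $XX^{-1}$ are uniformly discrete and that the hull of $X$ carries a non-trivial invariant probability measure.

Machado's arguments rest on an invariant notion of density, and in general there is none. Extending work of Hrushovski \cite{H20} and Machado \cite{MacDef}, Bj\"orklund and Hartnick \cite{BH23} twisted Meyer sets by quasimorphisms and obtained uniform approximate lattices whose hulls carry stationary measures, but no invariant ones. We show that Lagarias' theorem holds nevertheless, with no assumption on the group or on the hull.

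\begin{theorem}\label{ThmA}
Let $G$ be an lcsc group and let $X\subset G$ have finite covolume. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $X^{-1}X$ is uniformly locally finite.
\item $X\subset\Lambda F$ for an approximate lattice $\Lambda\subset G$ and a finite set $F\subset G$.
\end{enumerate}
More precisely, if $X\cF=G$ and $|X^{-1}X\cap gV|\le N$ for a compact symmetric identity neighbourhood $V$ and all $g\in G$, then one can arrange that
\[
\Lambda\subset (XX^{-1})^2,\quad F\subset X\quad\text{and}\quad |F|\le 2N\,m(\cF)/m(V).
\]
\end{theorem}

For relatively dense sets the approximate lattice is uniform, and it is controlled by the doubling constant of $X$ alone.

\begin{theorem}\label{ThmB}
Let $G$ be an lcsc group, $K\subset G$ a compact identity neighbourhood and $\ell,\sigma\ge1$. Suppose that $X\subset G$ satisfies
\[
|X\cap gK|\ge\ell\quad\text{and}\quad|X^{-1}X\cap gK|\le\sigma\ell\quad\text{for all }g\in G.
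\]
Then $X\subset\Lambda F$, where $|F|\le2\sigma$, the set $\Lambda$ is a uniform approximate lattice and a $2^{11}\sigma^{16}$-approximate subgroup, and $|\Lambda F\cap gK|\le32\sigma^8\ell$ for all $g\in G$.
\end{theorem}

Machado asked, for simple groups of higher rank, whether finite covolume of $X$ and uniform discreteness of $X^{-1}X$ suffice, and whether the number of translates can be bounded in terms of covolume and discreteness \cite[Questions 1 and 2]{MacLag}. Theorem \ref{ThmA} gives positive answers in all groups, with one proviso. The questions are worded with left translates $F\Lambda$, while we obtain right translates, as Machado does for amenable groups. Under hypothesis (i) this side is forced (Example \ref{ExSide}). We do not decide whether it can be changed when $G$ is simple and $X^{-1}X$ is uniformly discrete.

Theorem \ref{ThmA} makes the structure theory of approximate lattices \cite{H20,MacLin} available for sets which satisfy only a metric condition. For instance, by \cite[Theorem 7.4]{H20} every approximate lattice in a simple algebraic group over a local field is commensurable with a lattice or with an arithmetic approximate lattice. Hence:

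\begin{corollary}
Let $G$ be a non-compact simple algebraic group over a local field, for example $\mathrm{SL}_2(\bR)$. If $X\subset G$ has finite covolume and $X^{-1}X$ is uniformly discrete, then $X$ is covered by finitely many right translates of a lattice or of an arithmetic approximate lattice.
\end{corollary}

\subsection{Stationary measures on hulls}
The group $G$ acts by left translations on the Chabauty space $\mathscr C(G)$ of its closed subsets, and the \emph{hull} $\Omega_X$ of a closed set $X$ is its orbit closure. A probability measure $\nu$ on $\mathscr C(G)$ is \emph{non-trivial} if $\nu(\{\emptyset\})=0$. A probability measure $p$ on $G$ is \emph{admissible} if it is absolutely continuous and its support generates $G$ as a semigroup, and $\nu$ is \emph{$p$-stationary} if $p*\nu=\nu$.

Non-uniform approximate lattices were first defined in \cite{BH18}, by condition (ii) of the next theorem. Which definition is the right one is a problem of Caprace and Monod \cite[Problem 6.4]{CM}. Machado proved that (i) implies (ii). In the other direction he showed that a set as in (ii) is \emph{contained} in an approximate lattice of the closure of its commensurator \cite[Theorem 1.1]{MacDef}. We prove the full converse, and a single random walk suffices.

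\begin{theorem}\label{ThmC}
For a uniformly discrete approximate subgroup $\Lambda$ of an lcsc group $G$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\Lambda$ has finite covolume.
\item $\Omega_\Lambda$ carries a non-trivial $p$-stationary measure for every admissible $p$.
\item $\Omega_\Lambda$ carries a non-trivial $p$-stationary measure for some symmetric admissible $p$.
\item $G$ is unimodular and $\Omega_\Lambda$ carries a non-trivial $p$-stationary measure for some admissible $p$.
\end{enumerate}
\end{theorem}

Lagarias' theorem has a counterpart for random sets. Recall that a \emph{model set} is the projection to $G$ of $\Gamma\cap(G\times W)$, where $\Gamma$ is a lattice in a product $G\times H$ of locally compact groups and $W\subset H$ is a symmetric relatively compact identity neighbourhood. Model sets are approximate lattices (see \cite{MacDef}).

\begin{theorem}\label{ThmD}
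Let $p$ be a symmetric admissible measure on an lcsc group $G$ and let $\nu$ be a non-trivial $G$-ergodic $p$-stationary measure on $\mathscr C(G)$. Suppose that some uniformly locally finite set contains $P^{-1}P$ for $\nu$-almost every $P$. Then there are an approximate lattice $\Lambda$ and a finite set $F$ such that every $P\in\supp(\nu)$ lies in a left translate of $\Lambda F$. If $\nu$ is $G$-invariant, then $\Lambda$ can be chosen to be a model set.
\end{theorem}

This applies to the hitting times of any cross section with uniformly discrete return times in an ergodic probability-preserving action, as studied in \cite{BHK}. For amenable groups this case is due to Machado \cite{MacLag}. Invariance is needed in the last assertion, since there are uniform approximate lattices which are not commensurable with model sets \cite[Section 7.9]{H20}.

\subsection{Relation to quasimorphisms}
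The twists of \cite{BH23} turn quasimorphisms into sets of small doubling. Our results allow us to go back. A map $\psi:\Gamma\to L$ between groups is an \emph{Ulam quasimorphism} if $\psi(xy)\in\psi(x)\psi(y)T$ for a finite set $T\subset L$ and all $x,y\in\Gamma$. Fujiwara and Kapovich \cite{FK} determined the structure of these maps. The class is not stable under bounded perturbations, and they considered two larger classes which are. A map $\phi$ is a \emph{geometric}, respectively \emph{algebraic quasihomomorphism} if there is a finite set $T\subset L$ such that for all $x,y\in\Gamma$
\[
\phi(xy)\in\phi(x)T\phi(y)T,\quad\text{respectively}\quad\phi(xy)\in T\phi(x)T\phi(y)T.
\]
Whether every algebraic quasihomomorphism is equivalent to an Ulam quasimorphism is recorded as an open problem by Hartnick and Schweitzer \cite{HS}. Moravec \cite{Mor} settled the subclass defined by $\phi(xy)\in\phi(x)T\phi(y)$.

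\begin{theorem}\label{ThmE}
Let $\Gamma$ be a countable group, $L$ a group and $\phi:\Gamma\to L$ a map.
\begin{enumerate}[(i)]
\item Suppose that $\sup_{y\in\Gamma}|\{\phi(x)^{-1}\phi(xy)\mid x\in\Gamma\}|<\infty$. Then there are a finite index subgroup $\Gamma_o<\Gamma$, an Ulam quasimorphism $\psi:\Gamma_o\to L$ and a finite set $F\subset L$ with $\phi(x)\in\psi(x)F$ for all $x\in\Gamma_o$.
\item If $\phi$ is a geometric quasihomomorphism, then this holds with $\Gamma_o=\Gamma$.
\item If $\phi$ is an algebraic quasihomomorphism, then there are an Ulam quasimorphism $\psi:\Gamma\to L$ and a finite set $F\subset L$ with $\phi(x)\in F\psi(x)F$ for all $x\in\Gamma$.
\end{enumerate}
\end{theorem}

The classification in \cite{FK} thus extends to both classes, up to bounded perturbation. In particular, Brooks-type constructions such as the one proposed in \cite{FK} cannot produce exotic geometric quasihomomorphisms between free groups.

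\subsection{The harmonic stabilizer of a point set}
Fix a compact set $K\subset G$ and a symmetric random walk $(Z_n)$ on $G$. The \emph{harmonic density} $h_A(z)$ of a uniformly locally finite set $A$ is the long-time average of the expected number of points of $A$ in $zZ_nK$. It is a bounded harmonic function of the starting point $z$. Densities of this kind were used to study product sets in countable groups by Bj\"orklund and Fish \cite{BF}.

\begin{definition}
The \emph{harmonic $\eps$-stabilizer} of $X$ is the set
\[
S_\eps(X):=\{g\in G\mid \sup_{z\in G}h_{X\cap gX}(z)>\eps\}.
\]
\end{definition}

Our main technical result is Theorem \ref{Main}. It says that if $X^{-1}X$ is uniformly locally finite and the walk spends most of its time near $X$, then all the sets $S_\eps(X)^rX$ are uniformly locally finite. For suitable $K$ and $\eps$, finitely many right translates of $S_\eps(X)$ cover $X$.

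The counting scheme is the one Tao \cite{Tao} used for finite sets and Machado \cite{MacLag} ran along F\o lner sequences. The new difficulty lies in the supremum over $z$. It is needed to make $S_\eps(X)$ symmetric, but it destroys additivity: in a free group, infinitely many disjoint sets can each have density close to one as seen from a suitable point. We resolve this in Proposition \ref{Forget}. It implies that for two nearby points $q,q'$, with $q$ a typical point of $X$, the harmonic density of $qX^{-1}X\cap q'X^{-1}X$ is almost the same from any two given starting points. The proof combines the asymptotic constancy of bounded harmonic functions along the walk with a reversal of time, which is possible because $X^{-1}X$ is symmetric. It was suggested by Kaimanovich's theorem on double ergodicity of the Poisson boundary \cite{Kai}, but does not use it.

\subsection{Organization of the article}
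Section \ref{SecWalks} collects what we need about random walks. Section \ref{SecDiff} contains the time reversal argument, and Section \ref{SecStab} proves Theorem \ref{Main}.

The remaining two sections are independent of each other. Section \ref{SecLattices} deduces Theorems \ref{ThmA}, \ref{ThmB}, \ref{ThmC} and \ref{ThmD}, and Section \ref{SecQuasi} deduces Theorem \ref{ThmE}.

\section{Preliminaries on random walks}\label{SecWalks}
In this section $G$ is an lcsc group with left Haar measure $m$ and modular function $\chi$, so that $m(Bg)=\chi(g)m(B)$. We write $\check p$ for the image of a measure $p$ under inversion. We call a probability measure $p$ on $G$ \emph{full} if it is absolutely continuous and for every compact set $C$ there is $c>0$ with $p\ge c\,m|_C$. If $p$ is full, then so is $\check p$.

\begin{lemma}\label{Full}
If $p$ is admissible, then $\bar p:=\sum_{n\ge1}2^{-n}p^{*n}$ is full. It is symmetric if $p$ is, and every $p$-stationary measure is $\bar p$-stationary.
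\end{lemma}
\begin{proof}
The density of $p$ dominates a bounded, compactly supported function $f\ge0$ with positive integral. Since $f*f$ is continuous and non-zero, $p^{*2}\ge c\,m|_O$ for some $c>0$ and a non-empty open set $O$. The measure $p^{*k}*m|_O$ has the lower semicontinuous density $y\mapsto p^{*k}(yO^{-1})$, and at each $y$ this is positive for some $k$. So the density of $\bar p$ has a strictly positive lower semicontinuous minorant. The other assertions are clear.
\end{proof}

In particular, symmetric full measures exist. Let $p$ be full from now on. By truncating its density we find for every $\eta>0$ a compact symmetric identity neighbourhood $V$ and a constant $\alpha$ such that
\begin{equation}\label{Trunc}
\int_G f\,dp\le\eta\|f\|_\infty+\alpha\int_Vf\,dm\quad\text{for all bounded Borel functions }f\ge0.
\end{equation}

\begin{construction}[The harmonic mean]\label{Mean}
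For a bounded Borel function $f$ on $G$ put $\sP f(z):=\int f(zy)\,dp(y)$, and call $f$ \emph{harmonic} if $\sP f=f$. Since
\[
|\sP f(zk)-\sP f(z)|\le\|f\|_\infty\|\delta_k*p-p\|,
\]
the functions $\sP^jf$, $j\ge1$, are equicontinuous. We fix a non-principal ultrafilter $\omega$ on $\bN$ and define
\[
\sM f:=\lim_{n\to\omega}\frac1n\sum_{j=1}^n\sP^jf.
\]
By equicontinuity the limit is uniform on compact sets. Hence $\sM f$ is continuous and $\sP\sM f=\sM\sP f=\sM f$. The operator $\sM$ is linear and positive, commutes with left translations and fixes bounded harmonic functions. For a Borel set $B\subset G$ we put
\[
d(B):=\sM1_B(e)=\lim_{n\to\omega}\frac1n\sum_{j=1}^np^{*j}(B),\quad\text{so that}\quad\sM1_B(z)=d(z^{-1}B).
\]
Then $d$ is a finitely additive probability measure. We call $B$ \emph{null} if $d(B)=0$. In this case the continuous function $\sM1_B\ge0$ has $p$-integral zero and so vanishes identically. Thus left translates of null sets are null.
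\end{construction}

By a \emph{harmonic vector} we mean a family $H=(H_s)_{s\in I}$ of bounded harmonic functions, indexed by a countable set, such that the $\ell^2(I)$-norm $\|H(z)\|$ is bounded on $G$.

\begin{lemma}\label{Slow}
Let $H$ be a harmonic vector, $C\subset G$ compact and $t>0$. Then the open set
\[
\{z\in G\mid\|H(zc)-H(z)\|>t\text{ for some }c\in C\}
\]
is null.
\end{lemma}
\begin{proof}
Let $R:=\sup_z\|H(z)\|$ and $v(z):=\int\|H(zy)-H(z)\|^2\,dp(y)$. By harmonicity $v=\sP\|H\|^2-\|H\|^2$, so $\sM v=0$. Hence $\{v\ge\tau\}$ is null for every $\tau>0$.

Choose $\eta$ with $4R^2\eta\le t^2/2$, and let $V,\alpha$ be as in \eqref{Trunc}. For $c\in C$, Jensen's inequality gives
\begin{align*}
\|H(zc)-H(z)\|^2&\le\int\|H(zcy)-H(z)\|^2\,dp(y)\\
&\le\frac{t^2}2+\alpha\int_{CV}\|H(zy)-H(z)\|^2\,dm(y).
\end{align*}
Since $p$ is full, the last term is at most $\alpha'v(z)$ with $\alpha'$ independent of $z$ and $c$. So the set in question lies in $\{v\ge t^2/(2\alpha')\}$.
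\end{proof}

\section{Harmonic functions along difference sets}\label{SecDiff}
\subsection{Negligible sets and dense sets}
In order to treat subsets of $G$ and graphs of maps at the same time we work in the following generality.

\begin{setting}\label{Setting}
Let $G$ be an lcsc group with a full measure $p$. Let $E$ be an abstract group and $\pi:E\to G$ a homomorphism. For $A\subset E$, $B\subset G$ and a compact set $C\subset G$ we write
\[
A[B]:=A\cap\pi^{-1}(B)\quad\text{and}\quad N_A(C):=\sup_{z\in G}|A[zC]|.
\]
We say that $A$ is \emph{uniformly locally finite} if $N_A(C)<\infty$ for every compact $C$, or equivalently for one compact identity neighbourhood.
\end{setting}

The main case is $E=G$ with $\pi$ the identity. Uniformly locally finite sets are countable. The class is stable under subsets, finite unions, and left and right translations, and $N_{\gamma A}=N_A$ for $\gamma\in E$.

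\begin{definition}
A uniformly locally finite set $A\subset E$ is \emph{negligible} if $\pi(A)C$ is null for every compact $C\subset G$. It is \emph{$p$-dense} if for every $\eta>0$ there is a compact $C\subset G$ such that $\sM1_{\pi(A)C}\ge1-\eta$ everywhere on $G$.
\end{definition}

Both properties are invariant under left translations. If $\pi(A)$ is relatively dense, then $A$ is $p$-dense.

\subsection{Time reversal}
For the rest of this section we assume that $p$ is symmetric. Inversion does not respect left-invariant distances, so a neighbourhood of $D^{-1}$ can be much larger than a neighbourhood of $D$. For uniformly locally finite sets $D$ this can only be caused by the modular function.

\begin{lemma}\label{Reversal}
Let $\Delta\subset E$ be uniformly locally finite, $C\subset G$ compact and $\eta>0$. Then there are a compact set $V\subset G$ and a constant $\beta$ such that
\[
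d\big(\pi(D)^{-1}C\big)\le\eta+\beta\,\theta\,d\big(\pi(D)V\big)
\]
whenever $\theta>0$ and $D\subset\Delta$ satisfies $\chi(\pi(\delta))\le\theta$ for all $\delta\in D$.
\end{lemma}
\begin{proof}
Let $V,\alpha$ be as in \eqref{Trunc}, and choose $c>0$ with $p\ge c\,m|_{C^{-1}}$. Let $n\ge1$. Since $p^{*n}$ is symmetric and equal to $p^{*(n-1)}*p$, we have
\begin{align*}
p^{*n}\big(\pi(D)^{-1}C\big)&=\int p\big(x^{-1}C^{-1}\pi(D)\big)\,dp^{*(n-1)}(x)\\
&\le\eta+\alpha\sum_{\delta\in D}\int m\big(xV\cap C^{-1}\pi(\delta)\big)\,dp^{*(n-1)}(x).
\end{align*}
For $g\in G$ we have $m(xV\cap C^{-1}g)=\chi(g)\,m(xVg^{-1}\cap C^{-1})$, and $k\in xVg^{-1}$ if and only if $x\in kgV$. By Fubini's theorem,
\begin{align*}
\int m(xV\cap C^{-1}g)\,dp^{*(n-1)}(x)&=\chi(g)\int_{C^{-1}}p^{*(n-1)}(kgV)\,dm(k)\\
&\le\frac{\chi(g)}c\int p^{*(n-1)}(kgV)\,dp(k)=\frac{\chi(g)}c\,p^{*n}(gV),
\end{align*}
where the last step uses the symmetry of $p$ again. The sets $\pi(\delta)V$, $\delta\in D$, cover each point at most $N_\Delta(V)$ times. Therefore
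\[
p^{*n}\big(\pi(D)^{-1}C\big)\le\eta+\alpha c^{-1}N_\Delta(V)\,\theta\,p^{*n}\big(\pi(D)V\big),
\]
and it remains to average over $n$.
\end{proof}

\begin{proposition}\label{Unimodular}
If $X\subset E$ is $p$-dense and $X^{-1}X$ is uniformly locally finite, then $G$ is unimodular.
\end{proposition}
\begin{proof}
After a left translation we have $e\in X$, hence $X^{-1}\subset\Delta:=X^{-1}X$. Choose a compact set $C$ with $d(\pi(X)C)\ge7/8$, and let $X_t:=\{x\in X\mid\chi(\pi(x))\ge t\}$. Lemma \ref{Reversal} with $\eta=1/8$ and $D=X_t^{-1}$ gives $d(\pi(X_t)C)\le1/8+\beta/t$, which is at most $1/4$ for large $t$. Since $\chi$ is bounded above on $\pi(X\setminus X_t)C$, there is $R>0$ with $d(\{\log\chi\le R\})\ge5/8$.

Suppose that $\chi$ is non-trivial. Then $\log\chi$ maps the $p$-random walk to a non-degenerate symmetric random walk on $\bR$. The probability that such a walk lies in $[-R,R]$ at time $n$ tends to $0$. By symmetry $p^{*n}(\{\log\chi\le R\})\to1/2$, a contradiction.
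\end{proof}

\subsection{Independence of the starting point}
The next statement takes over the role which translation invariance plays in amenable groups.

\begin{proposition}\label{Forget}
Assume that $G$ is unimodular. Let $\Delta\subset E$ be symmetric and uniformly locally finite, and let $H$ be a harmonic vector. Then for all $\gamma\in E$, $g,g'\in G$ and $t>0$ the set
\[
\{q\in\gamma\Delta\mid\|H(\pi(q)^{-1}g)-H(\pi(q)^{-1}g')\|>t\}
\]
is negligible.
\end{proposition}
\begin{proof}
Replacing $g,g'$ by $\pi(\gamma)^{-1}g,\pi(\gamma)^{-1}g'$ we may assume that $\gamma=e$. As $\Delta$ is symmetric, the set in question is then $D^{-1}$, where
\[
D:=\{\delta\in\Delta\mid\|H(\pi(\delta)g)-H(\pi(\delta)g')\|>t\}.
\]
Let $V$ be compact and $z=\pi(\delta)v$ with $\delta\in D$ and $v\in V$. One of the vectors $H(zv^{-1}g)$ and $H(zv^{-1}g')$ has distance more than $t/2$ from $H(z)$. By Lemma \ref{Slow}, applied to the compact set $V^{-1}\{g,g'\}$, the set $\pi(D)V$ is null. Now Lemma \ref{Reversal} with $\theta=1$ shows that $d(\pi(D)^{-1}C)\le\eta$ for every compact $C$ and every $\eta>0$.
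\end{proof}

\section{The harmonic stabilizer}\label{SecStab}
\subsection{Statement of the main result}
We remain in Setting \ref{Setting}, with $p$ symmetric. Throughout this section $X\subset E$ is a $p$-dense set whose difference set $\Delta:=X^{-1}X$ is uniformly locally finite. By Proposition \ref{Unimodular}, $G$ is unimodular. We abbreviate $N(C):=N_\Delta(C)$. We will use repeatedly that a left translate $P$ of $X$ satisfies
\begin{equation}\label{Pencil}
P\subset q\Delta\quad\text{for all }q\in P.
\end{equation}

\begin{construction}[Harmonic densities]
Fix a compact set $K\subset G$. If $A\subset E$ is uniformly locally finite, then $n_A(z):=|A[zK]|$ is a bounded Borel function. We put
\[
h_A:=\sM n_A\quad\text{and}\quad\rho(A):=h_A(e).
\]
The function $h_A$ is harmonic and depends monotonically and finitely additively on $A$. Moreover,
\begin{equation}\label{Equiv}
0\le h_A\le N_A(K)\quad\text{and}\quad h_{\gamma A}(z)=h_A(\pi(\gamma)^{-1}z)\quad(\gamma\in E,\ z\in G).
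\end{equation}
For $\eps>0$ we define
\[
S=S_\eps(X):=\{\gamma\in E\mid\sup_{z\in G}h_{X\cap\gamma X}(z)>\eps\}.
\]
Clearly $S\subset XX^{-1}$. Since $X\cap\gamma^{-1}X=\gamma^{-1}(X\cap\gamma X)$, the set $S$ is symmetric.
\end{construction}

\begin{theorem}\label{Main}
In the above situation the following hold:
\begin{enumerate}[(i)]
\item For every $\eps>0$ and $r\ge1$ the set $S^rX$ is uniformly locally finite.
\item Suppose that $h_X\ge a>0$ on $G$ and $\rho(\Delta)\le b$, and let $\eps=a^2/(2b)$. Then $e\in S$, the set $S^2$ is a uniformly locally finite approximate subgroup, and $X\subset SF$ for some $F\subset X$ with $|F|\le2b/a$.
\item Suppose that $|X[zK]|\ge\ell\ge1$ and $|\Delta[zK]|\le\sigma\ell$ for all $z\in G$, and take $a=\ell$ and $b=\sigma\ell$ in (ii). Then $S^2$ is a $2^{11}\sigma^{16}$-approximate subgroup and $N_{S^rX}(K)\le2\sigma^2(4\sigma^3)^r\ell$ for all $r\ge1$.
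\end{enumerate}
\end{theorem}

Since $n_X\ge1_{\pi(X)K^{-1}}$ and $X$ is $p$-dense, Part (ii) applies with $a=1/2$ as soon as $K$ is large enough. If $G$ is trivial, then Part (iii) is a version of Tao's theorem on finite sets of small doubling \cite{Tao}. The proof of Theorem \ref{Main} takes up the rest of this section.

\subsection{Linked points}
We call $q,q'\in E$ \emph{linked} if $\rho(q\Delta\cap q'\Delta)>\eps/2$. This relation refers to the single starting point $e$. It is therefore not translation invariant, but it can be controlled by additivity.

\begin{lemma}\label{Degree}
Let $q\in E$, $z\in G$ and let $C\subset G$ be compact. Then
\begin{equation}\label{Sum}
\sum_{q'\in E[zC]}h_{q\Delta\cap q'\Delta}\le N(C)N(K).
\end{equation}
In particular, $q$ is linked to at most $2N(C)N(K)/\eps$ points of $E[zC]$.
\end{lemma}
\begin{proof}
We have $y\in q'\Delta$ if and only if $q'\in y\Delta$. So each $y\in q\Delta$ belongs to $q'\Delta$ for at most $N(C)$ points $q'\in E[zC]$. By linearity and positivity of $\sM$, every finite partial sum in \eqref{Sum} is at most $N(C)h_{q\Delta}\le N(C)N(K)$.
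\end{proof}

If two translates of $X$ have a large intersection as seen from \emph{some} starting point, then they are linked to each other almost everywhere:

\begin{lemma}\label{Linked}
Let $P,Q$ be left translates of $X$ with $\sup_zh_{P\cap Q}(z)>\eps$, and let $C\subset G$ be compact. Then the set
\[
B_C(P,Q):=\{q\in P\mid\text{some }q'\in Q[\pi(q)C]\text{ is not linked to }q\}
\]
is negligible.
\end{lemma}
\begin{proof}
For $s$ in the countable set $I:=\Delta^2[C]$ let $H_s:=h_{\Delta\cap s\Delta}$. By \eqref{Sum} the family $H=(H_s)_{s\in I}$ is bounded in $\ell^1(I)$, so it is a harmonic vector. Choose $g\in G$ with $h_{P\cap Q}(g)>\eps$.

Let $q\in B_C(P,Q)$, let $q'$ be as in the definition of this set, and put $s:=q^{-1}q'$. By \eqref{Pencil},
\[
\emptyset\neq P\cap Q\subset q\Delta\cap q'\Delta=q(\Delta\cap s\Delta).
\]
Hence $s\in I$, and \eqref{Equiv} yields
\[
H_s(\pi(q)^{-1}g)=h_{q\Delta\cap q'\Delta}(g)>\eps,\qquad H_s(\pi(q)^{-1})=\rho(q\Delta\cap q'\Delta)\le\eps/2.
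\]
Thus $\|H(\pi(q)^{-1}g)-H(\pi(q)^{-1})\|>\eps/2$. As $P$ lies in a left translate of $\Delta$, the lemma follows from Proposition \ref{Forget}.
\end{proof}

\subsection{Powers of the harmonic stabilizer}
\begin{lemma}\label{Powers}
Let $r\ge1$ and $\ell\ge1$. Let $C\subset G$ be a compact set such that every left translate $P$ of $X$ satisfies
\begin{equation}\label{Present}
d\big(\{z\in G\mid|P[zC]|\ge\ell\}\big)\ge1-\frac1{2r+2}.
\end{equation}
Then for every compact set $W\subset G$ we have
\[
N_{S^rX}(W)\le\frac{2N(C)N(W)}{\ell^{r+1}}\left(\frac{2N(C)N(K)}\eps\right)^r.
\]
\end{lemma}
\begin{proof}
Let $w\in G$ and let $Y$ be a finite subset of $(S^rX)[wW]$. For each $y\in Y$ choose $s_1,\dots,s_r\in S$ with $y\in s_1\cdots s_rX$, and put $P^y_i:=s_1\cdots s_iX$ for $0\le i\le r$. Then $P_0^y=X$ and $y\in P^y_r$. The set $P^y_{i-1}\cap P^y_i$ is a left translate of $X\cap s_iX$, so by Lemma \ref{Linked} the sets
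\[
B^y_i:=B_{C^{-1}C}(P^y_{i-1},P^y_i)\qquad(1\le i\le r)
\]
are negligible. Call $z\in G$ \emph{good for $y$} if $|P^y_i[zC]|\ge\ell$ for $0\le i\le r$ and $B^y_i[zC]=\emptyset$ for $1\le i\le r$. The second condition fails only on the null set $\bigcup_i\pi(B_i^y)C^{-1}$. By \eqref{Present}, the Borel set of points which are good for $y$ thus has $d$-measure at least $1/2$. Summing over $y$, we find one point $z\in G$ which is good for at least $|Y|/2$ elements of $Y$.

For this $z$ we count the tuples $(q_0,\dots,q_r,y)$ with the following properties: $q_0\in X[zC]$; for $1\le i\le r$ the point $q_i$ lies in $E[zC]$ and is linked to $q_{i-1}$; and $y\in(q_r\Delta)[wW]$. Choosing the entries from left to right and using \eqref{Pencil} and Lemma \ref{Degree}, we see that there are at most
\[
N(C)\left(\frac{2N(C)N(K)}\eps\right)^rN(W)
\]
such tuples.

On the other hand, let $z$ be good for $y\in Y$ and choose $q_i\in P^y_i[zC]$ arbitrarily for $0\le i\le r$. Then $\pi(q_i)\in\pi(q_{i-1})C^{-1}C$ and $q_{i-1}\notin B^y_i$, so $q_i$ is linked to $q_{i-1}$. Also $y\in P^y_r\subset q_r\Delta$. Hence there are at least $\ell^{r+1}|Y|/2$ tuples. Comparing the two bounds proves the lemma.
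\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}, Part (i)]
We have $P[zC]\neq\emptyset$ if and only if $z\in\pi(P)C^{-1}$. Since $X$ is $p$-dense, \eqref{Present} holds with $\ell=1$ for a suitable compact set $C$, and Lemma \ref{Powers} applies.
\end{proof}

\subsection{Two covering arguments}
\begin{proof}[Proof of Theorem \ref{Main}, Parts (ii) and (iii)]
By \eqref{Equiv}, every left translate $P$ of $X$ satisfies $\rho(P)\ge a$. Since $\Delta$ contains such a translate, we have $b\ge a$. Hence $\eps<a$ and $e\in S$.

We first cover $X$. Let $x_1,\dots,x_k\in X$ satisfy $x_ix_j^{-1}\notin S$ for $i\neq j$. The sets $P_i:=x_i^{-1}X$ lie in $\Delta$. For $i\ne j$ we have $P_i\cap P_j=x_i^{-1}(X\cap x_ix_j^{-1}X)$ and thus $\rho(P_i\cap P_j)\le\eps$. Let $\tau:=\sum_i\rho(P_i)\ge ka$. The Cauchy--Schwarz inequality for the finitely additive measure $\rho$ on $\Delta$ gives
\[
\tau^2\le\rho(\Delta)\sum_{i,j}\rho(P_i\cap P_j)\le b(\tau+k^2\eps)\le b\tau+\tau^2/2.
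\]
So $\tau\le2b$ and $k\le2b/a$. If $F=\{x_1,\dots,x_k\}$ is a maximal family of this kind, then $X\subset SF$.

Next we cover $S^4$, by a variant of Ruzsa's covering argument. For $f\in F$ let $X_f:=X\cap Sf$ and
\[
R_f:=\{\gamma\in S^4\mid\rho(\gamma X_f)\ge a/|F|\}.
\]
The sets $X_f$ cover $X$, so the sets $R_f$ cover $S^4$. For $\gamma\in R_f$ we have $\gamma X_f\subset S^4X$, and $\rho(S^4X)<\infty$ by Part (i). Hence a subset $R'_f\subset R_f$ for which the sets $\gamma X_f$, $\gamma\in R_f'$, are pairwise disjoint has at most $|F|\rho(S^4X)/a$ elements. If $R'_f$ is maximal, then $R_f\subset R'_fX_fX_f^{-1}\subset R'_fS^2$. Therefore $S^2$ is a $k'$-approximate subgroup with
\begin{equation}\label{Constant}
k'=|F|^2\rho(S^4X)/a.
\end{equation}
It is uniformly locally finite because $S^2\subset(S^2X)x^{-1}$ for $x\in X$. This proves (ii).

In the situation of (iii) we have $\eps=\ell/(2\sigma)$ and $N(K)\le\sigma\ell$, and \eqref{Present} holds for $C=K$ and all $r$. Lemma \ref{Powers} gives $N_{S^rX}(K)\le2\sigma^2(4\sigma^3)^r\ell$. In particular $\rho(S^4X)\le2^9\sigma^{14}\ell$. As $|F|\le2\sigma$, we obtain $k'\le2^{11}\sigma^{16}$ from \eqref{Constant}.
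\end{proof}

\section{Approximate lattices and their hulls}\label{SecLattices}
In this section $E=G$ is an lcsc group and $\pi$ is the identity. An approximate subgroup $\Lambda\subset G$ is uniformly discrete if and only if it is uniformly locally finite, since each power of $\Lambda$ is covered by finitely many translates of $\Lambda$. All powers then have both properties.

\subsection{Sets of finite covolume}
Let $P\subset G$ be such that $P^{-1}$ is uniformly locally finite, and let $V\subset G$ be compact and symmetric. The sets $x^{-1}V$, $x\in P$, cover each point at most $N_{P^{-1}}(V)$ times. Hence, for every Borel set $B$ and every $z\in G$,
\begin{equation}\label{Overlap}
\sum_{x\in P}m(V\cap xBz^{-1})=\sum_{x\in P}m(x^{-1}V\cap Bz^{-1})\le N_{P^{-1}}(V)\,\frac{m(B)}{\chi(z)}.
\end{equation}

\begin{proposition}\label{CovolDense}
Suppose that $X\cF=G$ with $m(\cF)<\infty$ and that $\Delta=X^{-1}X$ is uniformly locally finite. Then $G$ is unimodular. For every full measure $p$ and every $\eta>0$ there is a compact set $C\subset\cF$ with $\sM1_{XC}\ge1-2\eta$ on $G$. In particular, $X$ is $p$-dense.
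\end{proposition}
\begin{proof}
Let $P$ be a left translate of $X$. Then $P\cF=G$, and $P^{-1}\subset\Delta x^{-1}$ for all $x\in P$, so \eqref{Overlap} applies. For $B=\cF$ its left-hand side is at least $m(V)$. Taking for $V$ an identity neighbourhood we see that $\chi$ is bounded, hence trivial.

We may assume that $\eta<1/2$. Let $V,\alpha$ be as in \eqref{Trunc} and let $C\subset\cF$ be compact. The complement of $PC$ lies in $PB$ for $B:=\cF\setminus C$, and $p^{*n}(PB)\le\sup_zp(PBz^{-1})$ for all $n\ge1$. From \eqref{Trunc} and \eqref{Overlap} we get
\begin{equation}\label{Tight}
d(PC)\ge1-\eta-\alpha N_{P^{-1}}(V)\,m(\cF\setminus C).
\end{equation}
Choose $C$ with $\alpha N_\Delta(V)m(\cF\setminus C)\le\eta$ and put $H:=\sM1_{XC}$. For $x\in X$ and $P=x^{-1}X$ we have $P^{-1}\subset\Delta$. Thus $H\ge1-2\eta$ on $X$.

Now let $g\in G$ and $0<\tau<1-2\eta$. Applying \eqref{Tight} to $P=g^{-1}X$, with $\tau/2$ in place of $\eta$, we find a compact set $C'$ with $\sM1_{XC'}(g)\ge1-\tau$. By Lemma \ref{Slow}, applied to $H$ and $(C')^{-1}$, we have $H\ge1-2\eta-\tau$ on $XC'$ outside a null set. Therefore
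\[
H(g)=\sM H(g)\ge(1-2\eta-\tau)(1-\tau),
\]
and we let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
If (ii) holds, then $X^{-1}X\subset F^{-1}\Lambda^2F$ is uniformly locally finite.

Assume (i), and let $\cF$, $V$ and $N$ be as in the statement. By Proposition \ref{CovolDense}, $G$ is unimodular, so $\kappa:=m(V)^{-1}m|_V$ is symmetric. Choose a symmetric full measure $p'$ and put $p:=\kappa*p'*\kappa$, which is again symmetric and full. Given $0<\eta<1/2$, let $C\subset\cF$ be as in Proposition \ref{CovolDense} and set $K:=C^{-1}$. Then $X$ is $p$-dense and $h_X\ge\sM1_{XC}\ge1-2\eta$. By \eqref{Overlap} we have for all $n\ge1$
\[
\int n_\Delta\,dp^{*n}=\sum_{\delta\in\Delta}p^{*n}(\delta C)\le\sup_{z\in G}\sum_{\delta\in\Delta}\kappa(\delta Cz^{-1})\le\frac{N\,m(\cF)}{m(V)}=:b,
\]
so $\rho(\Delta)\le b$. Theorem \ref{Main}.(ii) provides a uniformly discrete approximate subgroup $\Lambda:=S^2\subset(XX^{-1})^2$ and a set $F\subset X$ with $X\subset\Lambda F$ and $|F|\le2b/(1-2\eta)$. As $|F|$ is an integer, we have $|F|\le2b$ if $\eta$ is small enough. Finally, $G=\Lambda F\cF$, so $\Lambda$ has finite covolume.
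\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Here $G=XK^{-1}$, so $X$ is $p$-dense for any symmetric full $p$. Apply Theorem \ref{Main}.(ii) and (iii), put $\Lambda:=S^2$, and note that $\Lambda F\subset S^2X$ and $G=\Lambda FK^{-1}$.
\end{proof}

\begin{example}\label{ExSide}
Let $\Gamma<G$ be a uniform lattice and let $t\in G$ be such that $\Gamma t\Gamma$ consists of infinitely many cosets of $\Gamma$. In $\mathrm{SL}_n(\bR)$, $n\ge2$, this excludes only countably many $t$. The set $X:=\Gamma\cup\Gamma t$ satisfies the conditions of Theorem \ref{ThmA}, but $XX^{-1}\supset\Gamma t\Gamma$ is not locally finite. Hence $X$ is not contained in $F\Lambda$ for any finite set $F$ and approximate lattice $\Lambda$.
\end{example}

\subsection{Stationary measures and finite covolume}
We recall that $\mathscr C(G)$ is compact and metrizable. The sets $\{P\mid P\cap C\neq\emptyset\}$ with $C$ compact are closed and generate its Borel $\sigma$-algebra. If $\Lambda$ is a uniformly discrete approximate subgroup, then by \cite[Lemma 4.6]{BH18}
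\begin{equation}\label{HullDiff}
Q^{-1}Q\subset\Lambda^2\quad\text{for all }Q\in\Omega_\Lambda.
\end{equation}

\begin{lemma}\label{Typical}
Let $p$ be full and let $\nu$ be a non-trivial $G$-ergodic $p$-stationary measure on $\mathscr C(G)$ which is concentrated on uniformly locally finite sets. Then $\nu$-almost every $P$ is $\check p$-dense and satisfies $\supp(\nu)\subset\Omega_P$.
\end{lemma}
\begin{proof}
Let $f$ be a bounded Borel function on $\mathscr C(G)$. By Hopf's ergodic theorem for Markov operators \cite{Krengel}, the averages $\frac1n\sum_{j=1}^n\int f(gP)\,dp^{*j}(g)$ converge almost everywhere. The limit $f^*$ has the same integral as $f$ and satisfies $f^*(P)=\int f^*(gP)\,dp(g)$ almost everywhere. By stationarity,
\[
\iint|f^*(gP)-f^*(P)|^2\,dp(g)\,d\nu(P)=0.
\]
Since $p$ is equivalent to Haar measure, ergodicity gives $f^*=\int f\,d\nu$ almost everywhere.

Let $(C_i)$ be an increasing exhaustion of $G$ by compact symmetric sets and let $W_i:=\{P\mid P\cap C_i\neq\emptyset\}$. Then $\nu(W_i)\to1$, and $gP\in W_i$ if and only if $g^{-1}\in PC_i$. So there is a conull Borel set $\Omega'$ on which
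\[
\frac1n\sum_{j=1}^n\check p^{*j}(PC_i)\to\nu(W_i)\quad\text{for all }i.
\]
By stationarity, $\nu$-almost every $P$ satisfies $gP\in\Omega'$ for Haar-almost every $g$. For such $P$ the continuous function $\sM1_{PC_i}$, formed with respect to $\check p$, equals $\nu(W_i)$ almost everywhere and hence everywhere. Thus $P$ is $\check p$-dense.

If an open set $O$ meets $\supp(\nu)$, then $GO$ is conull by ergodicity. Letting $O$ run through a countable base gives the second assertion.
\end{proof}

\begin{proposition}\label{DenseCovol}
Let $G$ be unimodular and let $p$ be full. Then every $p$-dense uniformly discrete approximate subgroup $\Lambda\subset G$ has finite covolume.
\end{proposition}
\begin{proof}
Choose a compact set $C$ with $\sM1_{\Lambda C}\ge1/2$. Let $B$ be a relatively compact Borel set with $BB^{-1}\cap\Lambda^2\subset\{e\}$. Then the sets $\lambda^{-1}B$, $\lambda\in\Lambda$, are pairwise disjoint, so for all $n\ge1$
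\begin{align*}
\int_B\sP^n1_{\Lambda C}\,dm&=\int m(B\cap\Lambda Cz^{-1})\,dp^{*n}(z)\\
&\le\int\sum_{\lambda\in\Lambda}m(\lambda^{-1}B\cap Cz^{-1})\,dp^{*n}(z)\le m(C).
\end{align*}
The limit defining $\sM1_{\Lambda C}$ is uniform on $B$, whence $m(B)\le2m(C)$.

We now build a fundamental domain as in \cite[Appendix A]{H20}. Choose a compact identity neighbourhood $U$ with $UU^{-1}\cap\Lambda^2=\{e\}$ and elements $g_i$ with $G=\bigcup_{i\ge1}Ug_i$. Put $B_0:=\emptyset$ and $B_i:=B_{i-1}\cup(Ug_i\setminus\Lambda^2B_{i-1})$. By induction $B_iB_i^{-1}\cap\Lambda^2\subset\{e\}$, so $\cF:=\bigcup_iB_i$ has measure at most $2m(C)$. By construction $G=\Lambda^2\cF$, and $\Lambda^2\subset\Lambda F$ for a finite set $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
The implication (i)$\Rightarrow$(ii) is \cite[Theorem 1.1.(3)]{MacDef}, and (ii)$\Rightarrow$(iii) is trivial.

Suppose that $\Omega_\Lambda$ carries a non-trivial $p$-stationary measure. By Lemma \ref{Full} we may assume that $p$ is full. By the Krein--Milman theorem the set of $p$-stationary probability measures on $\Omega_\Lambda$ has an extreme point other than $\delta_\emptyset$. This measure is ergodic, hence non-trivial. By Lemma \ref{Typical} some $P\in\Omega_\Lambda$ is $\check p$-dense, and $P^{-1}P\subset\Lambda^2$ by \eqref{HullDiff}.

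If $p$ is symmetric, then $G$ is unimodular by Proposition \ref{Unimodular}. This shows (iii)$\Rightarrow$(iv). For any $p$, a left translate of $P$ lies in $\Lambda^2\subset\Lambda F$ with $F$ finite, so $\Lambda$ is $\check p$-dense. Hence (iv)$\Rightarrow$(i) follows from Proposition \ref{DenseCovol}.
\end{proof}

\subsection{Stationary and invariant point processes}
For the last assertion of Theorem \ref{ThmD} we need the following theorem of Machado \cite[Theorem 1.1.(1)]{MacDef}.

\begin{lemma}\label{Star}
Let $\Lambda$ be a uniformly discrete approximate subgroup of an lcsc group $G$. If $\{R\in\mathscr C(G)\mid R^{-1}R\subset\Lambda^2\}$ carries a non-trivial $G$-invariant probability measure, then $\Lambda^8$ contains a model set.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThmD}]
We may assume that $p$ is full. By Lemma \ref{Typical} there is a $p$-dense set $X$ such that $X^{-1}X$ is uniformly locally finite and $\supp(\nu)\subset\Omega_X$. By Proposition \ref{Unimodular}, $G$ is unimodular. Theorem \ref{Main}.(ii) gives a uniformly discrete approximate subgroup $\Lambda_1$ and a finite set $F$ with $X\subset\Lambda_1F$. Then $\Lambda_1$ is $p$-dense, so it is an approximate lattice by Proposition \ref{DenseCovol}. The set
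\[
Z:=\{(P,Q)\in\Omega_X\times\Omega_{\Lambda_1}\mid P\subset QF\}
\]
is compact and $G$-invariant and contains $(X,\Lambda_1)$, so it projects onto $\Omega_X$. By \eqref{HullDiff} every $Q\in\Omega_{\Lambda_1}$ lies in a left translate of $\Lambda:=\Lambda_1^2$. This proves the first assertion.

Now let $\nu$ be invariant and put $k:=|F|$. For non-empty $P\in\Omega_X$ let $\widetilde P$ be the union of all $Q$ with $(P,Q)\in Z$. If $x\in P$, then each such $Q$ meets $xF^{-1}$, so $\emptyset\neq\widetilde P\subset xF^{-1}\Lambda_1^2$. The map $P\mapsto\widetilde P$ is $G$-equivariant. It is Borel, because for compact $C$ the condition $\widetilde P\cap C\neq\emptyset$ says that $P$ lies in the projection of a compact subset of $Z$.

Join two points $y,y'\in\widetilde P$ by an edge if $y^{-1}y'\in\Lambda_1^4$. The resulting graph is covered by $k$ cliques. So it has at most $k$ components, each of diameter less than $2k$, and every component $R$ satisfies $R^{-1}R\subset\Lambda_1^{8k}$. Choose $P$ according to $\nu$, and then a component $R$ of $\widetilde P$ uniformly at random. This is a Borel procedure, since locally finite sets can be enumerated in a Borel way. The law of $R$ is non-trivial and $G$-invariant. By Lemma \ref{Star} a power of $\Lambda_1$ contains a model set $\Lambda_o$.

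By Proposition \ref{CovolDense}, $\Lambda_o$ is $p$-dense, so $h_{\Lambda_o}\ge1/2$ for a suitable $K$. Since $\Lambda\Lambda_o$ is uniformly locally finite, a maximal set $F'\subset\Lambda$ for which the sets $\lambda\Lambda_o$, $\lambda\in F'$, are disjoint is finite. Then $\Lambda\subset F'\Lambda_o^2$. By symmetry $\Lambda$, and hence $\Lambda F$, is covered by finitely many right translates of $\Lambda_o$.
\end{proof}

\section{Quasimorphisms with non-commutative targets}\label{SecQuasi}
In this section $\Gamma$ is a countable group, $L$ is a group and $\phi:\Gamma\to L$ is a map. We use Setting \ref{Setting} with $G=\Gamma$, $E=\Gamma\times L$ and $\pi$ the first projection, and we identify $L$ with $\ker\pi$. Let $X\subset E$ be the graph of $\phi$. The letters $F,F_0,F_1,\dots$ always denote finite sets.

\subsection{Maps with few derivatives}
\begin{lemma}\label{Section}
Let $\Sigma\subset E$ be a symmetric set all of whose powers have finite fibres over $\Gamma$, and suppose that $X\subset\Sigma F$. If $\Gamma_o\subset\pi(\Sigma)$ is a subgroup, then there is an Ulam quasimorphism $\psi:\Gamma_o\to L$ such that $\{\psi(x)^{-1}\phi(x)\mid x\in\Gamma_o\}$ is finite.
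\end{lemma}
\begin{proof}
Let $\psi$ be any map whose graph lies in $\Sigma$. Then $\psi(y)^{-1}\psi(x)^{-1}\psi(xy)\in\Sigma^3\cap L$ and $\psi(x)^{-1}\phi(x)\in\Sigma^2F\cap L$. Both sets are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmE}, Part (i)]
The fibre of $X^{-1}X$ over $y$ is $\{\phi(x)^{-1}\phi(xy)\mid x\in\Gamma\}$, so $X^{-1}X$ is uniformly locally finite. Since $\pi(X)=\Gamma$, Theorem \ref{Main} applies with $K=\{e\}$. It gives an approximate subgroup $\Lambda\subset E$ with finite fibres such that $X\subset\Lambda F$. All powers of $\Lambda$ have finite fibres as well.

Since $\Gamma=\pi(\Lambda)\pi(F)$, the subgroup $\Gamma_o$ generated by $\pi(\Lambda)$ has finite index and equals $\pi(\Lambda)(\pi(F)\cap\Gamma_o)$. After replacing $\Lambda$ by a power we thus have $\pi(\Lambda)=\Gamma_o$, and Lemma \ref{Section} applies.
\end{proof}

\begin{example}
The passage to $\Gamma_o$ is necessary. Let the infinite dihedral group act on $\bZ$ in the usual way and let $\phi(x):=x.0$. Then $\phi(xy)-\phi(x)=\pm\phi(y)$ and $\phi$ is unbounded, but every $\bZ$-valued quasimorphism on this group is bounded.
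\end{example}

\subsection{Geometric quasihomomorphisms}
We need a variant of B.\,H.\ Neumann's covering lemma, with the usual proof.

\begin{lemma}\label{Neumann}
Let $B_1,\dots,B_k\subset\Gamma$ be symmetric sets containing $e$ such that $\Gamma=\bigcup_iB_iF$. Then $\Gamma=B_i^2F'$ for some $i$ and some finite set $F'$.
\end{lemma}
\begin{proof}
This is clear if $k=1$ or $\Gamma=B_k^2F$. Otherwise pick $g\notin B_k^2F$. Then $B_kg$ is disjoint from $B_kF$, so $B_k\subset\bigcup_{i<k}B_iFg^{-1}$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmE}, Part (ii)]
Suppose that $\phi(xy)\in\phi(x)T\phi(y)T$. Then the hypothesis of Part (i) holds. Let $\Lambda$, $F$ and $\Gamma_o=\pi(\Lambda)$ be as in its proof. Comparing each $\lambda\in\Lambda$ with the point of $X$ in the same fibre, we see that $\Lambda\subset XF_1$ for $F_1:=(\Lambda^2F\cap L)^{-1}$.

We claim that every $x\in\Gamma$ has a preimage $t\in E$ such that $\Lambda t$ and $\Lambda t^{-1}$ are covered by finitely many left translates of $\Lambda$. Let $g:=(x,\phi(x))$. The hypothesis on $\phi$ gives $X\subset gTXT$, hence $\Lambda\subset gT\Lambda FTF_1$. So $\Lambda$ is covered by finitely many right translates of the sets $\Lambda_t:=t\Lambda t^{-1}$, where $t\in gT$. Put $\Sigma_t:=\Lambda^2\cap\Lambda_t^2$. If $\lambda\in\Lambda\cap\Lambda_tf$, then $\Lambda\cap\Lambda_tf\subset\Sigma_t\lambda$. Thus $\Lambda$ is covered by finitely many right translates of the sets $\Sigma_t$, and $\Gamma$ by finitely many right translates of the sets $\pi(\Sigma_t)$. By Lemma \ref{Neumann} and symmetry, there is $t\in gT$ with $\Gamma=F_2\,\pi(\Sigma_t^2)$.

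For each $\lambda\in\Lambda$ there is now $s\in\Sigma_t^2$ such that $\lambda s^{-1}$ lies in the finite set $\Lambda^5[F_2]$. As $\Sigma_t^2\subset\Lambda_t^4$, it follows that $\Lambda\subset F_3\Lambda_t$. The same argument with $\Lambda$ and $\Lambda_t$ interchanged gives $\Lambda_t\subset F_4\Lambda$. Hence $\Lambda t\subset F_3t\Lambda$ and $\Lambda t^{-1}\subset t^{-1}F_4\Lambda$, which proves the claim.

Choose such a preimage for each element of a system of representatives of $\Gamma/\Gamma_o$. Let $R$ be the finite set consisting of these preimages, their inverses and $e$, and put $\Sigma:=R\Lambda R$. By the claim and induction, every power of $\Sigma$ is covered by finitely many left translates of $\Lambda$, and so has finite fibres. Since $\pi(\Sigma)=\Gamma$ and $X\subset\Sigma F$, Lemma \ref{Section} applies with $\Gamma$ in place of $\Gamma_o$.
\end{proof}

\subsection{Algebraic quasihomomorphisms}
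Part (iii) of Theorem \ref{ThmE} follows from Part (ii) and the next proposition.

\begin{proposition}
Let $T\subset L$ be a finite symmetric set containing $e$, and suppose that $\phi(xy)\in T\phi(x)T\phi(y)T$ for all $x,y\in\Gamma$. Then there is a geometric quasihomomorphism $r:\Gamma\to L$ with $r(x)\in T\phi(x)T$ for all $x\in\Gamma$.
\end{proposition}
\begin{proof}
We may assume that $L$ is countable. For $w,x\in\Gamma$ choose $l_w(x)\in T$ and $r_w(x)\in T\phi(x)T$ with
\[
\phi(wx)=l_w(x)\phi(w)r_w(x).
\]
We will obtain $r$ as a limit of maps $r_w$. Put $A_k(w):=\phi(w)^{-1}T^k\phi(w)$. Expanding $\phi(wxy)$ in two ways gives
\[
l_{wx}(y)\,\phi(wx)\,r_{wx}(y)=l_w(xy)l_w(x)^{-1}\,\phi(wx)\,r_w(x)^{-1}r_w(xy),
\]
and hence
\begin{equation}\label{Defect}
c_w(x,y):=r_w(x)^{-1}r_w(xy)r_{wx}(y)^{-1}\in A_3(wx).
\end{equation}
Moreover, for all $w,f\in\Gamma$ we have
\begin{equation}\label{Conj}
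A_3(wf)\subset\bigcup_{b\in T\phi(f)T}b^{-1}A_5(w)b.
\end{equation}

Let $\Gamma$ act on the compact metrizable space $(2^L)^\Gamma$ by $(\gamma.\zeta)(x):=\zeta(\gamma^{-1}x)$. Choose a minimal closed invariant subset $\Omega$ of the orbit closure of the point $A_5$. All values of all elements of $\Omega$ have at most $|T|^5$ elements, so we can pick $\zeta\in\Omega$ for which $T_0:=\zeta(e)$ has maximal size. Then
\[
O:=\{\zeta'\in\Omega\mid\zeta'(e)\supset T_0\}=\{\zeta'\in\Omega\mid\zeta'(e)=T_0\}
\]
is a non-empty open subset of $\Omega$. By minimality $\Omega=F_0^{-1}.O$ for a finite set $F_0\subset\Gamma$. Applying this to $x^{-1}.\zeta$, we see that every $x\in\Gamma$ can be written as
\begin{equation}\label{Syndetic}
x=x'f\quad\text{with }f\in F_0\text{ and }\zeta(x')=T_0.
\end{equation}

Choose $w_n\in\Gamma$ with $A_5(w_nx)\to\zeta(x)$ for all $x$. After passing to a subsequence, $r_{w_nx}(y)$ is eventually constant for all $x,y\in\Gamma$. Let $r(x)$ and $c(x,y)$ be the eventual values of $r_{w_n}(x)$ and $c_{w_n}(x,y)$. Given $x$ and $y$, write $x=x'f$ as in \eqref{Syndetic}. By \eqref{Defect} and \eqref{Conj} there is $b\in T\phi(f)T$ such that $b\,c(x,y)\,b^{-1}\in A_5(w_nx')$ for infinitely many $n$. Hence $b\,c(x,y)\,b^{-1}\in T_0$. So all $c(x,y)$ lie in the finite set
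\[
T_1:=\bigcup_{b\in T\phi(F_0)T}b^{-1}T_0b.
\]
Since $\phi(y)\in Tr(y)T$, we conclude from \eqref{Defect} that
\[
r(xy)\in r(x)\,T_1T\phi(y)T\subset r(x)\,T_1T^2\,r(y)\,T^2\quad\text{for all }x,y\in\Gamma.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} M.~Bj\"orklund and A.~Fish, \emph{Product set phenomena for countable groups}, Adv. Math. 275 (2015), 47--113.

\bibitem{BH18} M.~Bj\"orklund and T.~Hartnick, \emph{Approximate lattices}, Duke Math. J. 167 (2018), 2903--2964.

\bibitem{BH23} M.~Bj\"orklund and T.~Hartnick, \emph{Dynamics on spaces of quasimorphisms and applications to approximate lattice theory}, arXiv:2312.14100.

\bibitem{BHK} M.~Bj\"orklund, T.~Hartnick and Y.~Karasik, \emph{Intersection spaces and multiple transverse recurrence}, arXiv:2108.09064.

\bibitem{CM} P.-E.~Caprace and N.~Monod, \emph{Future directions in locally compact groups}, arXiv:1801.05187.

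\bibitem{FK} K.~Fujiwara and M.~Kapovich, \emph{On quasihomomorphisms with noncommutative targets}, Geom. Funct. Anal. 26 (2016), 478--519.

\bibitem{HS} T.~Hartnick and P.~Schweitzer, \emph{On quasioutomorphism groups of free groups and their transitivity properties}, J. Algebra 450 (2016), 242--281; arXiv:1403.2786.

\bibitem{H20} E.~Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

\bibitem{Kai} V.~A.~Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. 13 (2003), 852--861.

\bibitem{Kon} J.~Konieczny, \emph{Characterisation of Meyer sets via the Freiman--Ruzsa theorem}, J. Number Theory 253 (2023).

\bibitem{Krengel} U.~Krengel, \emph{Ergodic theorems}, de Gruyter Studies in Mathematics 6, Berlin, 1985.

\bibitem{Lag} J.~C.~Lagarias, \emph{Meyer's concept of quasicrystal and quasiregular sets}, Comm. Math. Phys. 179 (1996), 365--376.

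\bibitem{MacLag} S.~Machado, \emph{Small doubling for discrete subsets of non-commutative groups and a theorem of Lagarias}, arXiv:2304.12509.

\bibitem{MacLin} S.~Machado, \emph{The structure of approximate lattices in linear groups}, arXiv:2306.09899.

\bibitem{MacDef} S.~Machado, \emph{The definitions of approximate lattices}, arXiv:2310.10256.

\bibitem{Mor} P.~Moravec, \emph{Quasi-affine and quasi-quadratic maps of groups with non-abelian targets}, arXiv:2506.01577.

\bibitem{Tao} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008), 547--594.

\end{thebibliography}

\end{document}
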